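\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[proposition]{Example}
\newtheorem{rem}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tS}{\widetilde{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Generic point equivalence and commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ and $S$ be piecewise linear maps of $[0,1]$ with slopes $\pm\beta^m$, arbitrary real intercepts, and ergodic invariant densities bounded above and below. Suppose that no power of $\beta$ is a Pisot number and no conjugate of $\beta$ has modulus one. We prove that $T$ and $S$ have the same generic points, up to a countable set, if and only if they are commensurable. We also prove that two different real bases have the same normal numbers exactly when they are multiplicatively dependent Pisot numbers, leaving open only pairs of Salem numbers that generate the same field.
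\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>1$ be a real number and put $T_\beta(x)=\{\beta x\}$ on $[0,1]$. A number is normal in base $\beta$ if its $T_\beta$-orbit is equidistributed for the measure of Parry \cite{Par}. For any map $T$ with a distinguished invariant probability measure, the points with equidistributed orbits are called {\bf $T$-generic}, and $N(T)$ denotes the set of them. Two maps are {\bf generic point equivalent} if these sets agree. By the work of Maxfield \cite{Max}, Cassels \cite{Cas} and Schmidt \cite{WSch}, two integer bases have the same normal numbers exactly when they have a common power. Schweiger \cite{Sch}, whose proof was corrected by Vandehey \cite{Van}, showed for a wide class of maps that a relation $T^k=S^l$ forces equivalence, and he conjectured the converse. Kraaikamp and Nakada \cite{KN} disproved this by means of jump transformations. Akiyama, Kaneko and Kim \cite{AKK} found many more equivalent maps. For a Pisot number $\beta$, they showed that $T_\beta$ is equivalent to every piecewise linear map with slopes $\pm\beta^m$, intercepts in $\Q(\beta)$, and an ergodic invariant density bounded above and below.

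This leaves the question behind Schweiger's conjecture: what relation between two maps is forced by having the same generic points? The results of this kind that we know have a Pisot base on one side. Bertrand-Mathis \cite{BM} distinguished multiplicatively independent Pisot bases, and Hochman and Shmerkin \cite{HS} removed the assumption on one of the two bases. For integer bases, Dayan, Ganguly and Weiss \cite{DGW} treated irrational intercepts, and Manai \cite{Man} determined the $C^2$ maps that preserve normality. See \cite{Alg} for open problems beyond Pisot bases.

In this article we answer the question for the maps of \cite{AKK} in the opposite arithmetic situation, with arbitrary real intercepts. We call $T$ and $S$ {\bf commensurable} if the local affine maps $T^k\circ S^{-l}$ with slopes in any bounded range form a finite set. This covers common iterates, bounded jump transformations and the examples of \cite{AKK}. Suppose that no power of $\beta$ is a Pisot number and no conjugate of $\beta$ has modulus one; for instance, $\beta$ may be transcendental or a rational non-integer. We prove that the inclusion $N(T)\subset N(S)$ then holds if and only if $T$ and $S$ are commensurable (Theorem~\ref{main}). Thus Schweiger's conjecture becomes true for these maps when a common iterate is replaced by commensurability.

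There are two further results. Wall \cite{Wal} proved that all rational affine maps preserve normality in an integer base. We show that in a base which is neither Pisot nor Salem, the affine maps preserving normality form a discrete family (Theorem~\ref{wall}). From this we deduce the extension of the Maxfield--Cassels--Schmidt classification to real bases, apart from pairs of Salem numbers in one field (Theorem~\ref{bases}).

The proof follows the difference between a $T$-orbit and an $S$-orbit. If the maps are not commensurable, a conjugate of this difference escapes to infinity, and a sparse feedback turns the difference into a Markov chain of positive entropy. In Section 2 we state a criterion for such a chain to have full dimension. It is in the spirit of \cite{BQ,DGW}, and its proof, given in the appendix, rests on the inverse theorem of Hochman \cite{Hoc} and a recent inequality of Kittle and Kogler \cite{KK}. Section 3 constructs the feedback. Section 4 contains the main theorems, and Section 5 gives examples.

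\section{Criteria for equivalence and for full dimension}

Let $\lambda$ be the Lebesgue measure. We denote by $\PP_\beta$ the class of maps $T$ of a compact interval, which is $[0,1]$ unless stated otherwise, with the following two properties. First, there is a finite partition into intervals $J_i$ such that
\[
T(x)=\epsilon_i\beta^{m_i}x+b_i\quad(x\in J_i),\qquad \epsilon_i=\pm1,\quad m_i\in\N,\quad b_i\in\R .
\]
Second, $T$ has an ergodic invariant probability measure $\mu_T$ with $c^{-1}\lambda\le\mu_T\le c\lambda$ for some $c$. Genericity refers to $\mu_T$. We have $T_\beta\in\PP_\beta$ by \cite{Par}.

A {\bf branch} of $T^k$ is its restriction to an open interval $U$ such that none of $U,\dots,T^{k-1}(U)$ contains an endpoint of a $J_i$. A point is {\bf regular} if its orbit avoids these endpoints. The orbits of the countably many other points depend on conventions. For this reason, inclusions and equalities between sets of generic points are understood up to countable sets.

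If $T^k|_U$ and $S^l|_U$ are branches, then $T^k=g\circ S^l$ on $U$ for a unique affine map $g$. We call $g$ a {\bf transition} of size $|S^l(U)|$. The maps are {\bf commensurable} if, for each $C$, only finitely many transitions satisfy $C^{-1}\le|g'|\le C$. They are {\bf weakly commensurable} if, for each $C$, only finitely many such transitions occur with size at least $C^{-1}$.

The sufficiency of commensurability is the argument of \cite{AKK}. It uses the Pyatetskii-Shapiro criterion \cite[Theorem 2.1]{AKK}: a point is $S$-generic if the upper frequency of its visits to each interval $I$ is $O(\mu_S(I))$.

\begin{proposition}\label{suff}
If $T,S\in\PP_\beta$ are commensurable, then $N(T)=N(S)$.
\end{proposition}

\begin{proof}
Let $x$ be $T$-generic and regular for both maps, and let $M$ bound all the $m_i$. Let $k(l)$ be the least $k$ with $|(T^k)'(x)|\ge|(S^l)'(x)|$. Then $k(l)\le Ml$, and each value is taken at most $M$ times. Moreover $T^{k(l)}(x)=g(S^l(x))$ with $g$ in a fixed finite set $G$. Hence the upper frequency of the event $S^l(x)\in I$ is at most $M^2\mu_T(\bigcup_{g\in G}g(I))=O(\mu_S(I))$. The other inclusion is symmetric.
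\end{proof}

For the converse we need the following criterion. Here $H$ is the Shannon entropy.

\begin{proposition}\label{chain}
Let $B>1$, let $\Omega\subset\R$ be compact and let $V\subset\R$ be finite. Let $(s_n)_{n\ge0}$ be a stationary Markov chain on $\Omega$ which moves from $s$ to $Bs+v$, $v\in V$, with probability $p_v(s)$, where each $p_v$ is Lipschitz. Let $\eta$ be the law of $s_0$. Suppose that $H(s_n\mid s_0)\ge cn$ for some $c>0$ and all $n$. Then there do not exist $\kappa<1$ and sets $E_m$, each a union of at most $2^{\kappa m}$ dyadic intervals of length $2^{-m}$, such that $\eta(E_m)\to1$.
\end{proposition}

No Diophantine condition is placed on $B$ or $V$. The proof is in the appendix.

\section{Conjugate expansions}

We call $T\in\PP_\beta$ {\bf arithmetic} if there is an open interval $U$ with the following property. Whenever a branch of $T^k$, $k\ge1$, maps a subinterval of $U$ into $U$, the absolute value of its slope is a Pisot or Salem number. If no power of $\beta$ is Pisot or Salem, then no map in $\PP_\beta$ is arithmetic. The map $T_\beta$ is mixing \cite{Roh}, so every $U$ has returns at two consecutive times. Hence $T_\beta$ is arithmetic only if $\beta$ is Pisot or Salem.

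A {\bf conjugation} consists of a complete valued field $\K$, an embedding $\sigma:\Q(\beta)\to\K$ such that $\alpha=\sigma(\beta)$ satisfies $|\alpha|>1$, and an additive map $\phi:\R\to\K$ with $\phi(cx)=\sigma(c)\phi(x)$ for $c\in\Q(\beta)$. We may prescribe $\phi$ freely on a basis of $\R$ over $\Q(\beta)$. In particular, we may take it injective. A regular point with $T^k(x)\in J_{i_k}$ has the expansion $x=-\sum_{k\ge0}b_{i_k}/(T^{k+1})'(x)$. We put
\[
\Phi_T(x)=-\sum_{k\ge0}\frac{\phi(b_{i_k})}{\sigma((T^{k+1})'(x))},\qquad \Delta_T=\phi-\Phi_T .
\]
Evaluating expansions at a conjugate outside the unit disc is a familiar device; see for instance \cite{Sol}. The function $\Phi_T$ is bounded and continuous on the set of regular points, and all statements about it refer to that set. We have
\begin{equation}\label{fe}
\Delta_T(T(x))=\sigma(T'(x))\Delta_T(x).
\end{equation}

It is convenient to make the slope constant. For each sign $\epsilon$, take one copy of $(0,1)$ at level $j=0$, and one copy of the interior of $J_i$ at each level $1\le j<m_i$. Place these {\bf floors} disjointly in $\R$ by coordinates $\epsilon\beta^jx+c$. Here $c$ depends on the floor, and $c=0$ for $(\epsilon,j)=(1,0)$. Let $\tT$ raise the level by one, except that the point of level $m_i-1$ over $x\in J_i$ goes to the point of level $0$ and sign $\epsilon\epsilon_i$ over $T(x)$. Then $\tT$ has slope $\beta$ everywhere and preserves a measure with density bounded above and below. In particular,
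\begin{equation}\label{bdd}
\lambda(\tT^{-n}E)\le C\lambda(E)\qquad(n\ge0).
\end{equation}
A point of a floor is called generic if the underlying $x$ is. Put $\Delta_T(\epsilon\beta^jx+c)=\epsilon\alpha^j\Delta_T(x)$ and again $\Phi_T=\phi-\Delta_T$. Then $\Delta_T\circ\tT=\alpha\Delta_T$, and on each floor $\Phi_T$ is a rescaled copy of the original function plus a constant.

Fix $T,S\in\PP_\beta$. A {\bf pair} $(s,K)$ consists of an {\bf offset} $s\in\R$ and an open interval $K$, such that $K$ lies in a floor of $\tS$ and $K+s$ lies in a floor of $\tT$. Its size is $|K|$. Suppose that $U\subset K$ and that $\tS^n|_U$ and $\tT^n|_{U+s}$ are branches. Then $\tT^n(z+s)=\tS^n(z)+s'$ on $U$, and we call $(s',\tS^n(U))$ a {\bf descendant} of order $n$. The number $s'-\beta^ns$ lies in a finite set depending only on $n$. We use two elementary facts.
\begin{enumerate}
\item[(D1)] If $(s+t,K)$ is a pair and the $\beta^n|t|$-neighbourhood of an interval $K'$ lies in $\tS^n(U)$, then the same branches give the descendant $(s'+\beta^nt,K')$ of $(s+t,K)$.
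\item[(D2)] There are $n_0$ and $\delta>0$ such that every pair of size $\ell\le4\delta$ has a descendant of order $n_0$ and size $10\ell$.
\end{enumerate}
For (D2), take $\beta^{n_0}\ge30$. A short interval is cut at most once by the branches of each of $\tT^{n_0}$ and $\tS^{n_0}$, and we keep the longest of the at most three pieces. We fix $n_0$ and $\delta$, chosen so that (D2) also holds with $T$ replaced by $S$. By iteration, every pair has descendants of size greater than $4\delta$ and of arbitrarily large order.

For a pair $(s,K)$ and $z\in K$ put
\[
\Psi_s(z)=\Delta_T(z+s)-\Delta_S(z)=\phi(s)-\Phi_T(z+s)+\Phi_S(z).
\]
Let $M=\sup|\Phi_T|+\sup|\Phi_S|$. For a descendant as above and $z\in U$, we have
\begin{equation}\label{key}
\Psi_{s'}(\tS^n(z))=\alpha^n\Psi_s(z),\qquad |\alpha^{-n}\phi(s')-\Psi_s(z)|\le M|\alpha|^{-n}.
\end{equation}
Let $Z_\rho$ be the set of offsets of pairs $(s,K)$ with $|K|\ge\rho$ on which $\Psi_s$ is constant. We call the conjugation {\bf rigid} if $Z_\rho$ is finite for every $\rho>0$.

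\begin{lem}\label{rigid}
If $T$ or $S$ is not arithmetic, then there is a rigid conjugation.
\end{lem}

\begin{proof}
Exchanging the maps replaces $Z_\rho$ by $-Z_\rho$, so we may assume that $T$ is not arithmetic. We always take $\phi$ injective. Since $\tT^n$ has slope $\beta^n$ and bounded range, every interval contains regular points $y\ne y'$ with $\tT^n(y)=\tT^n(y')$ for some $n$. Then $\Phi_T(y)-\Phi_T(y')=\phi(y-y')\ne0$. Thus $\Phi_T$ is constant on no interval.

Suppose that some $Z_\rho$ is infinite. Then there are distinct $s_i\to s$ and one interval on which all the $\Psi_{s_i}$ are constant. Put $t_i=s_{i+1}-s_i$. On a fixed interval $U$, the difference $\Phi_T(y+t_i)-\Phi_T(y)$ equals a constant $c_i$. Take $y\ne y'$ in $U$ outside a countable set, and integers $k_i$ with $k_it_i\to y'-y$. By continuity, $c_i\to0$ and $k_ic_i\to\Phi_T(y')-\Phi_T(y)$. If $\K$ is non-archimedean, then $|k_ic_i|\le|c_i|$, so $\Phi_T$ is constant on $U$, which is impossible. If $\K=\mathbb{C}$, then $c_i/t_i$ converges to each of these difference quotients, so $\Phi_T$ is affine on $U$.

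If $\beta$ is not an algebraic integer, then $\Q(\beta)$ has a non-archimedean absolute value with $|\beta|>1$, and we are done. Let $\beta$ be an algebraic integer. Choose a complex conjugation for each Galois conjugate $\alpha$ with $|\alpha|>1$, and suppose that none is rigid. Each of these finitely many functions $\Phi_T$ is affine on an interval. By ergodicity and \eqref{fe}, each is locally affine on an open dense set. So all are affine on one interval $U\subset[0,1]$, with nonzero slopes. If a branch of slope $\pm\beta^n$ maps a subinterval of $U$ into $U$, then comparing slopes in \eqref{fe} gives $\alpha^n=\beta^n$ for all these $\alpha$. Hence $\beta^n$ is Pisot or Salem, and $T$ is arithmetic. This is a contradiction.
\end{proof}

For the rest of the section we fix a rigid conjugation. Choose $\delta_1>0$ so small that each of the finitely many numbers $\beta^{n_0}\zeta+v-\zeta'$ either vanishes or exceeds $2\delta_1(\beta^{n_0}+1)$ in absolute value. Here $\zeta,\zeta'\in Z_\delta$, and $v$ is a possible value of $s'-\beta^{n_0}s$ for a descendant of order $n_0$. A pair $(s,K)$ is {\bf safe} if $|K|>4\delta$ and $\dist(s,Z_\delta)>2\delta_1$.

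Two descendants of one pair, with offsets $s_1,s_2$ and orders $n_1,n_2$, are {\bf separated} if
\[
|\alpha^{-n_1}\phi(s_1)-\alpha^{-n_2}\phi(s_2)|>2M(|\alpha|^{-n_1}+|\alpha|^{-n_2}).
\]
This property is unchanged by the perturbation in (D1), which adds $\phi(t)$ to both terms on the left. By \eqref{key}, further descendants of two separated descendants have different offsets whenever they have the same total order.

\begin{lem}\label{safe}
If $\Psi_s$ is not identically zero on $K$, then $(s,K)$ has two separated safe descendants of positive order. For pairs with $|K|\ge\rho$ and $\dist(s,Z_\rho)\ge\rho'>0$, the orders can be bounded by a number $\ell(\rho,\rho')$.
\end{lem}

\begin{proof}
First, if $\Psi_s$ is constant on an interval, then the constant is $0$. Indeed, the descendants of size at least $\delta$ coming from that interval have offsets in the finite set $Z_\delta$, and we let $n\to\infty$ in \eqref{key}.

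It follows that $\Psi_s$ takes two different nonzero values on $K$. Choose small neighbourhoods of two points where it does so. From each take a descendant of large order and size greater than $4\delta$. By \eqref{key} their offsets have large $|\phi|$, so they are not in $Z_\delta$.

Now apply (D2) repeatedly, keeping the size above $4\delta$. Suppose that two successive offsets $u,u'$ are within $2\delta_1$ of $\zeta,\zeta'\in Z_\delta$. By the choice of $\delta_1$ we have $u'-\zeta'=\beta^{n_0}(u-\zeta)$. The first offset is not in $Z_\delta$, so this cannot continue forever, and we reach a safe pair. The two safe pairs are separated by \eqref{key}, provided that the neighbourhoods were small and the orders large.

The pairs of size $\rho$ with $\dist(s,Z_\rho)\ge\rho'$ form a compact family, and $\Psi_s$ is non-constant on each of them. By (D1), having two separated safe descendants of given orders is an open condition. This gives the uniform bound.
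\end{proof}

\begin{proposition}\label{construct}
Fix a rigid conjugation. If $\Psi_{s_*}$ is not identically zero for a pair $(s_*,K_*)$, then there are uncountably many $z\in K_*$ such that $z+s_*$ is $T$-generic and $z$ is not $S$-generic.
\end{proposition}

\begin{proof}
\emph{Step 1: states.}
Let $\mathcal K$ be the finite set of intervals $(i\delta,(i+1)\delta)$, $i\in\Z$, which lie in floors of $\tS$. Let $\Omega$ be the set of pairs $(s,K)$ with $K\in\mathcal K$ and $\dist(s,Z_\delta)\ge\delta_1$. For each $K$ the offsets form a finite union $\Omega_K$ of compact intervals. Put $r=\min(\delta,\delta_1)$ and $\ell_0=\ell(\delta,\delta_1)$. The interval of a safe pair contains three consecutive members of $\mathcal K$. Taking the middle one in (D1), we get the following.
\begin{itemize}
\item[(*)] If $(s,K)$ has a safe descendant of order $n$, if $(s+t,K)$ is a pair, and if $\beta^n|t|\le r$, then the same branches give a descendant of $(s+t,K)$ in $\Omega$.
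\end{itemize}

For $K\in\mathcal K$, apply (D2) to $\tS$ alone repeatedly, each time keeping the middle tenth of the descendant. This gives $z_K\in K$ and $r_0>0$ such that, for every $n$, the ball of radius $r_0\beta^{-n}$ about $z_K$ lies in $K$ and carries a branch of $\tS^n$. In particular, the orbits of the points $z_K$ stay a definite distance from the endpoints of the floors.

\emph{Step 2: good offsets.}
Let $\varepsilon,\varepsilon'\in(0,1)$. We will choose $\rho<r_0$, then $\rho'$, and then a large integer $L$. Put $n_1=L-\ell_0-\ell(\rho,\rho')$. An offset $s\in\Omega_K$ is {\bf good} if $y=z_K+s$ satisfies three conditions.
\begin{enumerate}
\item The ball of radius $\rho\beta^{-n_1}$ about $y$ carries a branch of $\tT^{n_1}$.
\item $\dist(\tT^{n_1}(y)-\tS^{n_1}(z_K),Z_\rho)\ge\rho'$.
\item The segment of a $T$-orbit underlying $y,\dots,\tT^{n_1}(y)$ has empirical measure within Wasserstein distance $\varepsilon$ of $\mu_T$.
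\end{enumerate}
By \eqref{bdd}, condition (1) fails on a set of measure $O(\sum_{i<n_1}\rho\beta^{i-n_1})=O(\rho)$, and (2) fails on a set of measure $O(\rho'\,\#Z_\rho)$. By the ergodic theorem, the measure of the set where (3) fails tends to $0$ as $L\to\infty$. So we can arrange that the offsets which are not good have measure at most $\varepsilon'$.

For a good offset, the ball of radius $\rho\beta^{-n_1}$ about $z_K$ gives a descendant of order $n_1$. We call this passage a {\bf run}. By Lemma~\ref{safe}, the run can be continued to two separated safe descendants of total order at most $L-\ell_0$.

\emph{Step 3: a Markov chain.}
Let $(s,K)\in\Omega$ and $0\le j<\ell_0$. If $s$ is good, take the two descendants just described. Otherwise take two separated safe descendants of order at most $\ell_0$. Extend each by passages between safe pairs, each of order at most $\ell_0$, until its total order $n$ first satisfies $j+n\ge L$. Then $j'=j+n-L$ again lies in $[0,\ell_0)$. We call these the two {\bf plans} of $(s,K,j)$.

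Put $h=r\beta^{-L-\ell_0}/2$. Cover $\R$ by the intervals $I=((i-1)h,(i+1)h)$, and let $\chi_I$ be the associated partition of unity by tent functions. A {\bf label} is a triple $(I,K,j)$ such that $I$ meets $\Omega_K$. For each label choose a representative in $I\cap\Omega_K$, good if possible. The label is {\bf bad} if this is not possible.

We define a chain on the triples $(s,K,j)$. Draw the label $(I,K,j)$ with probability $\chi_I(s)$. Toss a fair coin, and follow the corresponding plan of the representative. By (*), this leads to a descendant $(s',K')\in\Omega$ of $(s,K)$, and the new state is $(s',K',j')$.

Encode $(s,K,j)$ by the real number $u=\beta^{-j}s+c_{K,j}$, with constants that keep different $(K,j)$ apart. Put $B=\beta^L$. Since $n-j'=L-j$, each step has the form $u\mapsto Bu+v$ with $v$ in a finite set. The transition probabilities are Lipschitz.

Generate the labels from an auxiliary sequence of independent uniform variables. Fix these variables and the initial state. Two coin sequences which first differ at some step pass through separated descendants at that step, so they lead to different final states. Therefore
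\[
H(u_n\mid u_0)\ge n\log2
\]
for every initial distribution. Thus Proposition~\ref{chain} applies to every stationary measure of the chain.

\emph{Step 4: bad labels are rare.}
There are at most $C_1B$ labels, where $C_1$ does not depend on $\varepsilon$, $\varepsilon'$ or $L$. The interval of a bad label either consists of offsets in $\Omega_K$ which are not good, or contains one of the boundedly many boundary points of $\Omega_K$. So, after enlarging $C_1$, there are at most $C_1\varepsilon'B$ bad labels when $L$ is large. We choose $\varepsilon'$ with $4C_1(\varepsilon')^{\varepsilon}\le1/2$.

Consider sequences of $n$ labels and $n$ coins that contain at least $\varepsilon n$ bad labels. Their number is at most
\[
2^n\cdot2^n(C_1B)^n(\varepsilon')^{\varepsilon n}\le(B/2)^n .
\]
Each sequence determines $u_n-B^nu_0$, and so confines $u_0$ to an interval of length $O(B^{-n})$. Suppose that an ergodic stationary measure gave the bad labels probability greater than $\varepsilon$. By the ergodic theorem, the union of these intervals would have measure tending to $1$. This contradicts Proposition~\ref{chain}.

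By ergodic decomposition, every stationary measure gives the bad labels probability at most $\varepsilon$. The chain is Feller on a compact space, and the probability of a bad label is a continuous function of the state. The Krylov--Bogolyubov argument therefore gives an $N$ such that, from every initial state, the expected number of bad labels in $N$ steps is at most $2\varepsilon N$.

Taking $L$ large, we conclude that each pair in $\Omega$ has a descendant in $\Omega$, of order between $NL$ and $NL+\ell_0$, such that all but a proportion $3\varepsilon$ of the time is spent in runs. Call this an $\varepsilon$-block.

\emph{Step 5: concatenation.}
By Lemma~\ref{safe} and (*), the pair $(s_*,K_*)$ has a descendant in $\Omega$. Continue it by $1/i$-blocks for $i=2,3,\dots$. Repeat stage $i$ so often that the length of a block of stage $i+1$ is negligible compared with the time elapsed. Between stages, insert a free choice of one of two separated safe descendants, followed by (*).

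The corresponding subintervals of $K_*$ are nested with their closures and shrink to a point $z$. The free choices give uncountably many such points. During a run, the orbits of $z+s_*$ and $z$ follow the same branches as those of the point $y$ of Step 2 and of $z_K$. At time $i$ of the run they are within $O(\beta^{i-n_1})$ of those orbits. By (3), the point $z+s_*$ is $T$-generic. By the choice of the $z_K$, the $S$-orbit underlying $z$ visits some fixed interval with frequency zero. So $z$ is not $S$-generic.
\end{proof}

\section{Non-arithmetic slope condition}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $T,S\in\PP_\beta$ be maps of $[0,1]$ which are not both arithmetic. If $N(T)\subset N(S)$, then $T$ and $S$ are weakly commensurable. If $\beta$ has no Galois conjugate of modulus one, in particular if it is transcendental, then the following are equivalent:
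\begin{enumerate}
\item $N(T)\subset N(S)$;
\item $N(T)=N(S)$;
\item $T$ and $S$ are commensurable.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal D$ be the set of descendants of the pair $(0,(0,1))$. Consider a transition $g$ with $T^k=g\circ S^l$ on $U$, where the two branches have slopes $\pm\beta^p$ and $\pm\beta^q$ and $|p-q|$ is bounded. The interval $U$ gives a member of $\mathcal D$ of order $\min(p,q)$. Its size is comparable to that of $g$, and its offset determines $g$ up to finitely many possibilities. So it suffices to count offsets in $\mathcal D$.

Suppose that $N(T)\subset N(S)$, and take a rigid conjugation from Lemma~\ref{rigid}. Proposition~\ref{construct} shows that $\Psi_0$ vanishes on $(0,1)$. By \eqref{key}, the members of $\mathcal D$ of size at least $\rho$ have offsets in the finite set $Z_\rho$. Hence the maps are weakly commensurable.

Now take any conjugation, rigid or not. Every subinterval of $(0,1)$ gives members of $\mathcal D$ of size at least $\delta$ and of arbitrarily large order. We have just seen that their offsets lie in a finite set. By \eqref{key} and continuity, $\Psi_0$ vanishes for this conjugation too. Applying \eqref{key} again, we see that
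\begin{equation}\label{bounded}
\phi\text{ is bounded on the offsets of }\mathcal D,\text{ for every conjugation.}
\end{equation}

The offsets have the form $\sum_{j<n}\beta^jv_j$, with the $v_j$ in a finite set. Choose a basis of the $\Q(\beta)$-span of this set in which the coordinates of its elements lie in $\Z[\beta]$. Let $\pi$ be one coordinate, extended to a $\Q(\beta)$-linear map $\R\to\Q(\beta)$. Applying \eqref{bounded} to $\phi=\sigma\circ\pi$, we find that the numbers $\pi(s)$ are bounded for every absolute value of $\Q(\beta)$ with $|\beta|>1$.

If $\beta$ is transcendental, the $\pi(s)$ are integer polynomials in $\beta$ with bounded coefficients. The absolute value given by the degree shows that their degrees are bounded, so there are finitely many of them.

Let $\beta$ be algebraic with no conjugate of modulus one. At an archimedean place with $|\beta|<1$, the $\pi(s)$ are bounded by a geometric series. At a non-archimedean place with $|\beta|\le1$, they are bounded by $1$. The finitely many other places were treated above. So again there are finitely many $\pi(s)$.

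Thus (1) implies (3). Proposition~\ref{suff} shows that (3) implies (2), and (2) trivially implies (1).
\end{proof}

We say that an affine map $h$ {\bf preserves} $N(T)$ on an interval $K$ if $K$ and $h(K)$ lie in $[0,1]$ and $h(N(T)\cap K)=N(T)\cap h(K)$.

\begin{theorem}\label{wall}
Let $T\in\PP_\beta$ be non-arithmetic and let $C>1$. Only finitely many affine maps $h$ with $C^{-1}\le|h'|\le C$ preserve $N(T)$ on an interval of length at least $C^{-1}$.
\end{theorem}

\begin{proof}
Take $S=T$ and a rigid conjugation. If the translation by $s$ preserves $N(T)$ on $K$, then $\Psi_s$ vanishes on $K$ by Proposition~\ref{construct}. So $s\in Z_{|K|}$, and the assertion holds for translations.

Suppose that it fails in general. Then there are distinct affine maps $h_i\to h$ which preserve $N(T)$ on a common interval. For large $i$, the maps $g_i=h_{i+1}^{-1}\circ h_i$ preserve $N(T)$ on a fixed interval $K$. They tend to the identity and differ from it, so only finitely many of them are translations.

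As in Lemma~\ref{rigid}, choose regular points $y\ne y'$ in $K$ with $\tT^n(y)=\tT^n(y')$. The translation by $w=y'-y$ preserves $N(T)$ on a small interval $U$ about $y$. Conjugating by $g_i$, we see that the translation by $g_i'w$ preserves $N(T)$ on $g_i(U)$. These are infinitely many translations on intervals of length bounded below, which is a contradiction.
\end{proof}

When the two sets of generic points are equal, nothing need be assumed about the slopes of the second map.

\begin{cor}\label{arbitrary}
Let $T\in\PP_\beta$ be non-arithmetic. Let $S$ be any piecewise linear expanding map of $[0,1]$, with any distinguished invariant probability measure. If $N(S)=N(T)$, then $T$ and $S$ are weakly commensurable.
\end{cor}

\begin{proof}
A point is generic if and only if its image is. So every transition preserves $N(T)$ on the interval $S^l(U)$, and Theorem~\ref{wall} applies.
\end{proof}

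\begin{theorem}\label{bases}
Let $\beta\ne\gamma$ be real numbers greater than $1$ which are not two Salem numbers generating the same field. Then $N(T_\beta)=N(T_\gamma)$ if and only if $\beta$ and $\gamma$ are multiplicatively dependent Pisot numbers.
\end{theorem}

\begin{proof}
If $\beta$ is Pisot, then $N(T_\beta)=N(T_{\beta^k})$ by \cite[Theorem 3.3]{AKK}. This gives the sufficiency. For the necessity, suppose that $N(T_\beta)=N(T_\gamma)=N$.

\emph{Case 1: one of the bases is neither Pisot nor Salem.}
Then Theorem~\ref{wall} applies to $N$. Let $\beta<\gamma$. Since both maps are linear near $0$, the set $N$ extends to a subset of $(0,\infty)$ that is invariant under the multiplicative group $G$ generated by $\beta$ and $\gamma$. Say that $c>0$ is a period on $(0,\ell)$ if
\[
x\in N\iff x+c\in N\qquad\text{whenever }0<x<x+c<\ell .
\]
The points $x/\gamma$ and $(x+1)/\gamma$ have the same image under $T_\gamma$. So each $c\in G$ is a period on $(0,\gamma c)$.

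By Theorem~\ref{wall}, the group $G$ is not dense. After rescaling by powers of $\beta$, the same theorem shows that the ratios $\ell/c$ of all periods are bounded. Write $G=\theta^{\Z}$ with $\theta>1$. Then $\gamma\ge\theta^2$, and $\theta$ is not an integer. We get a contradiction by a Euclidean algorithm, as in \cite{FW}. Let $c$ be a period on $(0,\kappa c)$ with $\kappa\ge\theta^2$. Then $\theta c$ is also a period there.

Suppose that $\theta^2<\theta+1$. Adding $\theta c$ and then subtracting $c$, we see that $(\theta-1)c$ is a period on $(0,(\kappa-1)c)$. The new ratio is $(\kappa-1)/(\theta-1)$. This map of $\kappa$ is expanding, and its fixed point $1/(2-\theta)$ is less than $\theta^2$. So iteration gives unbounded ratios.

Suppose that $\theta^2\ge\theta+1$. On $(0,(1+\theta)c)$, add $c$ when possible and subtract $\theta c$ otherwise. This is a rotation of a circle of length $(1+\theta)c$, and it preserves $N$. Hence $t=c\dist(\theta,\Z)\in(0,c/2]$ is a period on this interval. Using the period $c$, we see that $t$ is a period on all of $(0,\kappa c)$. The ratio has at least doubled, and iteration again gives unbounded ratios.

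\emph{Case 2: one base is Pisot and the other is Pisot or Salem.}
Let $\beta$ be Pisot, and suppose that the bases are multiplicatively independent. By \cite[Theorem 1.10]{HS}, every ergodic $T_\gamma$-invariant measure of positive entropy is carried by $N(T_\beta)$. Taking such a measure other than the Parry measure, we get a contradiction. So the bases have a common power. A power of a Salem number is not Pisot, so both bases are Pisot.

\emph{Case 3: both bases are Salem.}
We may assume that $\gamma\notin\Q(\beta)$. Let $T=T_\beta$, and let $S(x)=\gamma^{-1}T_\beta(\gamma x)$ on $[0,1/\gamma]$. Take $\K=\R$, let $\sigma$ be the inclusion, and choose $\phi$ with $\phi(1)=0$ and $\phi(1/\gamma)=1/\gamma$. Then $\Phi_T$ has slope $0$ and $\Phi_S$ has slope $1$ on every floor. So every $Z_\rho$ is empty. Proposition~\ref{construct} gives uncountably many $z\in N\cap(0,1/\gamma)$ with $\gamma z\notin N$. This is impossible, because $\gamma z=T_\gamma(z)$.
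\end{proof}

\begin{rem}
Theorem~\ref{main} fails if both maps are arithmetic. Let $c=\sum_{k\ge1}2^{-k!}$ and $S(x)=\{2x+c\}$. A point $x$ is $S$-generic exactly when $x+c$ is normal in base $2$, so $N(S)=N(T_2)$ by the theorem of Rauzy \cite{Rau}. But the transitions of bounded slope include translations by $(1-2^n)c$ modulo $1$, and these are all distinct. The dichotomy between Theorem~\ref{wall} and the theorem of Wall resembles the characterization of arithmetic lattices by dense commensurators, due to Margulis.
\end{rem}

\begin{rem}
Three cases are not settled here. We do not treat arithmetic maps with Salem slopes, and in particular we do not know whether a Salem number and its square have the same normal numbers. The difference of the two orbits then has only polynomially many possible values, so Proposition~\ref{chain} does not apply. If $\beta$ has a conjugate of modulus one, we prove weak commensurability to be necessary and commensurability to be sufficient, but we do not close the gap between them. Finally, we need at least one of the two maps to have all its slopes in $\pm\beta^{\N}$.
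\end{rem}

\section{Examples}

\begin{exam}
Let $T\in\PP_\beta$, and let $S(x)=T^{k(x)}(x)$ for a step function $k$ with values in $\N$. A transition of bounded slope is a branch of a bounded iterate of $T$, or the inverse of one. So $S$ is commensurable with $T$. Thus the phenomenon of \cite{KN} is accounted for by condition (3) of Theorem~\ref{main}.
\end{exam}

\begin{exam}
The maps $T_\beta^2$ and $T_{\beta^2}$ have the same slope, and the first is always equivalent to $T_\beta$. If $\beta$ is not a Salem number, then by Theorem~\ref{bases} the second is equivalent to $T_\beta$ only when $\beta$ is Pisot. For instance, the bases $\sqrt2$ and $2$ have different normal numbers. So do the bases $3/2$ and $9/4$, and the bases $\pi$ and $\pi^2$.
\end{exam}

\begin{exam}
Let $\beta$ be neither Pisot nor Salem. By Theorem~\ref{wall}, only finitely many $c\in[0,1/2]$ are such that $x\mapsto x+c$ preserves normality in base $\beta$ on $(0,1/2)$. Likewise, only finitely many $c\in[1/2,1]$ are such that $x\mapsto cx$ preserves it on $(0,1)$. In an integer base, every rational $c$ has these properties.
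\end{exam}

\begin{exam}
For $\beta>2$ and $0\le t\le\lceil\beta\rceil/\beta-1$, put
\[
S_t(x)=\begin{cases}\{\beta x\}, & x<\lfloor\beta\rfloor/\beta-t,\\ \beta x-\beta+1, & \text{otherwise.}\end{cases}
\]
By \cite[Example 4.4]{AKK}, these maps belong to $\PP_\beta$, and they are all equivalent if $\beta$ is Pisot. Now let $\beta$ be transcendental and let $t\ne t'$. Between the two moving discontinuities, $S_t-S_{t'}$ is an integer polynomial of degree one in $\beta$. All intercepts have degree at most one. So on each common branch there, $S_t^n-S_{t'}^n$ is an integer polynomial of degree $n$ in $\beta$. This gives infinitely many transitions of slope $1$. By Theorem~\ref{main}, neither of $N(S_t)$ and $N(S_{t'})$ contains the other. So for transcendental $\beta$, no two members of this family are equivalent.
\end{exam}

\appendix
\section{Dimension of stationary measures}

We prove Proposition~\ref{chain}. Let $X$ be a real random variable which is finitely supported given some side information $\xi$. Let $Q_r(X)$ be the interval containing $X$ in a grid of mesh $r$ with an independent, uniformly distributed origin. Let $G$ be an independent standard Gaussian variable. Put
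\[
W(X|\xi;r)=r^{-2}\,\E\Var(X\mid\xi,Q_r(X)),\qquad R(X|\xi;r)=r^{-2}\,\E\Var(X\mid\xi,X+rG).
\]
Both quantities decrease when more side information is given.

We use three facts about them. The first is the inequality of Kittle and Kogler \cite[Theorem 1.3]{KK}, applied to the conditional laws; their local variance is $4W$. For independent copies $(X_i,\xi_i)$ of $(X,\xi)$,
\begin{equation}\label{KKineq}
MH(X|\xi)-H\Big(\sum_{i=1}^MX_i\,\Big|\,\xi_1,\dots,\xi_M\Big)\le120M^2\int_0^\infty W(X|\xi;r)\,\frac{dr}{r}.
\end{equation}
As explained in \cite{KK}, a version with an unspecified constant was obtained independently by OpenAI.

The second is the formula of Guo, Shamai and Verd\'u \cite{GSV} for the mutual information in a Gaussian channel:
\begin{equation}\label{GSVeq}
\int_r^\infty R(X|\xi;t)\,\frac{dt}{t}=I(X;X+rG\mid\xi).
\end{equation}
The right side is at most $H(X|\xi)$, and also at most $H(\lfloor X/r\rfloor\mid\xi)+1$.

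Third, let $D=X-X'$, where $X'$ is a conditionally independent copy of $X$ given $\xi$. Then
\begin{equation}\label{pair}
R(X|\xi;r)\ge\frac1{2\sqrt2\,r^2}\,\E\big[D^2e^{-D^2/4r^2}\big].
\end{equation}
To see this, let $\varphi_r$ be the density of $rG$. Let $\mu$ be the law of $X$ given $\xi$, and put $p=\mu*\varphi_r$. The expected conditional variance is
\[
\int\frac1{2p(y)}\iint(x-x')^2\varphi_r(y-x)\varphi_r(y-x')\,d\mu(x)\,d\mu(x')\,dy .
\]
Now use $p\le\varphi_r(0)$ and $\varphi_r*\varphi_r=\varphi_{\sqrt2r}$.

Let $P^n_s$ be the law of the first $n$ increments $v$ of the chain started at $s$. Coupling step by step gives
\begin{equation}\label{TV}
\|P^n_s-P^n_{s'}\|_{\mathrm{TV}}\le CB^n|s-s'|.
\end{equation}

\medskip
\emph{Step 1: one small scale carries a definite variance.}
Put $W_n(r)=W(s_n|s_0;r)$. Then $W_n(r)\le\min(1,C/r^2)$. Given the initial states, a sum of $M$ independent copies of $s_n$ takes at most $(M+1)^{n\#V}$ values. As in \cite{KK}, we apply \eqref{KKineq} with a fixed large $M$ and use $H(s_n|s_0)\ge cn$. We get $\int_0^\infty W_n(r)\,dr/r\ge3c_1n$ for some $c_1>0$. Hence, for large $n$,
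\begin{equation}\label{energy}
\int_0^{e^{-c_1n}}W_n(r)\,\frac{dr}{r}\ge c_1n .
\end{equation}

Now take a sum $\Sigma$ of $M'$ independent copies, and a scale $r$ with $M'W_n(r)\le1$. Condition on the initial states and on an independent grid cell $Q_r$ for each copy. The variable $D$ in \eqref{pair} is then a sum of $M'$ independent symmetric variables bounded by $r$. We have $\E D^2=2M'r^2W_n(r)\le2r^2$, and so
\[
\E D^4\le3(\E D^2)^2+r^2\E D^2\le7r^2\,\E D^2 .
\]
Jensen's inequality for the measure weighted by $D^2$ gives $\E[D^2e^{-D^2/4r^2}]\ge e^{-7/4}\E D^2$. Therefore $R(\Sigma\mid\text{initial states};r)\ge M'W_n(r)/10$.

If $W_n\le1/M'$ throughout $(0,e^{-c_1n}]$, then \eqref{GSVeq} and \eqref{energy} give
\[
n\,\#V\log(M'+1)\ge M'c_1n/10 .
\]
This is false for a fixed large $M'$. So there is $c_2>0$ such that, for every large $n$, some $r\le e^{-c_1n}$ satisfies $W_n(r)\ge c_2$.

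\medskip
\emph{Step 2: from one scale to many.}
Fix such $n$ and $r$. Let $w$ be the word of the $j$ increments that follow time $n$. By \eqref{TV}, given $s_0$ and $Q_r(s_n)$, the joint law of $(s_n,w)$ is within $CB^jr$ of the product of its marginals. Let $J$ be the largest integer with $CB^Jr\le c_2/2$. For $0\le j\le J$ we obtain
\[
\E\Var(s_n\mid s_0,Q_r(s_n),w)\ge c_2r^2/2 .
\]
Given these data, $s_{n+j}-B^js_n$ is constant, and $s_{n+j}$ lies in an interval of length $B^jr$. So \eqref{pair} gives
\[
R(s_{n+j}|s_0;t)\ge c_2/(4B^2)\qquad(B^jr\le t\le B^{j+1}r).
\]
Put $N=n+J$. Conditioning on $s_{J-j}$ and using stationarity, we see that $R(s_N|s_0;t)$ satisfies the same bound. By \eqref{GSVeq}, there is $c_3>0$ such that, for arbitrarily large integers $k$ and suitable $N=O(k)$,
\begin{equation}\label{linear}
H(\lfloor2^ks_N\rfloor\mid s_0)\ge c_3k .
\end{equation}

\medskip
\emph{Step 3: convolution.}
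We adapt Hochman's argument for self-similar measures \cite{Hoc}. Write $H_k(\mu)$ for the entropy in base $2$ of $\mu$ with respect to the dyadic intervals of length $2^{-k}$. For such an interval $I$ of length $2^{-a}$, let $\eta^I$ be the conditional measure of $\eta$ on $I$, rescaled to $[0,1]$. Expectations over $I$ use the weights $\eta(I)$.

Let $1/(2Bk)\le B^n2^{-a}\le1/k$. Let $\nu_I$ be the law of $s_n-B^ns_0$ given $s_0\in I$. By \eqref{TV}, the law of $s_n$ given $s_0\in I$ is within $O(1/k)$ in total variation of the convolution of $\nu_I$ with the conditional law of $B^ns_0$. Let $\nu_I'$ be $\nu_I$ dilated by the factor $2^aB^{-n}$, which has order $k$. We get
\begin{equation}\label{conv}
H_k(\eta^I)-O(1)\le H_k(\eta^I*\nu_I')\le H_k(\text{law of }s_n\text{ given }s_0\in I)+O(\log k).
\end{equation}
Averaging over $I$ gives $H_{a+k}(\eta)\le H_a(\eta)+H_k(\eta)+O(\log k)$ whenever $2^a\ge k$. Hence $d=\lim H_k(\eta)/k$ exists.

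Now suppose, contrary to the proposition, that sets $E_m$ as in its statement exist. Apply \eqref{conv} with $k=m$. We get
\[
H_m(\eta^I)\le\kappa m+m\,\mathbb{P}(s_n\notin E_m\mid s_0\in I)+O(\log m).
\]
Let $\varepsilon<(1-\kappa)/2$. Call $I$ {\bf saturated} for $\eta$ if $H_m(\eta^I)>(1-\varepsilon)m$. By Markov's inequality, the saturated intervals of any fixed length $2^{-a}\le1/m$ have total $\eta$-measure at most $\tau_m$, where $\tau_m\to0$ as $m\to\infty$.

We use the inverse theorem \cite[Theorem 2.7]{Hoc}. Given $\varepsilon$ and $m$, there is $\delta'>0$ such that the following holds for large $k$ and probability measures $\mu,\nu$ on $[0,1]$ with $H_k(\mu*\nu)<H_k(\mu)+\delta'k$. All but $\varepsilon k$ of the levels $i\le k$ are of one of two kinds. Either the intervals of level $i$ saturated for $\mu$ have $\mu$-measure greater than $1-\varepsilon$, or those with $H_m(\nu^I)<\varepsilon m$ have $\nu$-measure greater than $1-\varepsilon$. Summing the entropy of $\nu$ over the levels, we obtain
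\begin{equation}\label{inv}
H_k(\nu)\le3\varepsilon k+2\sum_{i\le k}\mu(\text{saturated intervals of level }i)+O(m).
\end{equation}

Take $k$ and $N$ as in \eqref{linear}, and put $n=N$ and $a=\lceil\log_2(kB^N)\rceil=O(k)$. Choose $I$ of length $2^{-a}$ at random and put $\mu=\eta^I$. Choose an interval $[l,l+1)$, $l\in\Z$, at random according to $\nu_I'$. Let $\nu$ be the corresponding conditional measure, translated to $[0,1]$. There are only $O(k)$ possible values of $l$. By \eqref{linear} and concavity of entropy,
\[
\E H_k(\nu)\ge c_3k-O(\log k).
\]
Since $a=O(k)$, we have $\E H_k(\mu)=H_{a+k}(\eta)-H_a(\eta)=dk+o(k)$. By \eqref{conv} and concavity, $\E H_k(\mu*\nu)\le dk+o(k)$. The difference $H_k(\mu*\nu)-H_k(\mu)$ is always at least $-O(1)$, so it is less than $\delta'k$ with probability tending to $1$.

Taking expectations in \eqref{inv} and letting $k\to\infty$, we get $c_3\le3\varepsilon+2\tau_m$. This is false when $\varepsilon$ is small and $m$ is large. The proof of Proposition~\ref{chain} is complete.

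\end{document}
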